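\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\p{\partial}
\def\eps{\varepsilon}
\def\ga{\gamma}
\def\ka{\kappa}
\def\om{\omega}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Spinning detonation waves]{Spinning detonation waves for the inviscid reactive Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spinning detonation, ZND model, helical symmetry, step, transonic shock, Hopf bifurcation.}
\subjclass[2020]{35L67, 35B32, 35Q31, 76L05, 80A25.}

\begin{abstract}
We prove that the two-dimensional reactive Euler equations for a polytropic gas with one-step Arrhenius kinetics have spinning detonation waves. These are exact solutions on an infinite cylinder whose curved shock front advances into a uniform gas by a screw motion. The step of the screw decides the type of the equations behind the front. Above a critical step, the pressure and the flow direction solve a first order elliptic system, and the Hopf bifurcation from the planar wave involves no loss of derivatives. We verify the required spectral condition in two regimes. The first has arbitrary heat release, large activation energy and adiabatic exponent near one. The second has weak heat release and any adiabatic exponent in $(1,2)$. Thus spinning waves exist for a nonempty open set of parameters, with no spectral hypothesis.
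\end{abstract}

\maketitle

\section{Introduction and main results}

We ask whether a detonation running into a uniform gas can have a curved front which rotates as it advances. The gas fills the cylinder $\mathbb R\times\mathbb T_L$, $\mathbb T_L=\mathbb R/L\mathbb Z$, which models the narrow gap between two coaxial tubes. Its motion obeys the Zeldovich--von Neumann--D\"oring (ZND) system
\begin{equation}\label{znd}
\begin{cases}
\p_t\rho+\operatorname{div}(\rho{\bf u})=0,\\
\p_t(\rho{\bf u})+\operatorname{div}(\rho{\bf u}\otimes{\bf u})+\nabla p=0,\\
\p_t(\rho E)+\operatorname{div}((\rho E+p){\bf u})=0,\\
\p_t(\rho z)+\operatorname{div}(\rho z{\bf u})=-\rho z\,r(T).
\end{cases}
\end{equation}
Here $\rho=1/\tau$ is the density, ${\bf u}=(u_1,u_2)$ the velocity, $p$ the pressure and $z$ the mass fraction of reactant. The temperature, the total energy and the sound speed are
\[
T=p\tau,\qquad E=\frac12|{\bf u}|^2+\frac{T}{\ga-1}+Qz,\qquad c=\sqrt{\ga T},
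\]
where $\ga>1$ and $Q>0$ is the heat release. The rate $r$ is of Arrhenius type above an ignition temperature $T_i$ and vanishes below it.

We first describe the planar wave, in the frame where its shock rests at $x_1=0$. Choose units so that $\rho=u_1=r(T)=1$ just behind the shock, and let $M$ be the Mach number there. The pressure and temperature there are $p_N=T_N=1/(\ga M^2)$. We write
\begin{equation}\label{rate}
q=(\ga-1)M^2Q,\qquad r(T)=\exp\big(\Theta(1-T_N/T)\big)\quad\text{for }T>T_i .
\end{equation}
So $q$ is the heat release divided by the enthalpy behind the shock, and $\Theta$ is the activation energy divided by $T_N$. By the jump conditions, the unburnt gas in $x_1<0$ has the state
\begin{equation}\label{up}
\tau=R,\quad {\bf u}=(R,0),\quad p=p_-=p_N+1-R,\quad z=1,\qquad R=1+\frac{2(1-M^2)}{(\ga+1)M^2}.
\end{equation}
Its temperature is $T_-=Rp_-$, and its Mach number $M_-$ is given by
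\[
\delta:=M_-^{-2}=\frac{2\ga M^2-\ga+1}{2+(\ga-1)M^2}.
\]
We call $(\ga,M,q,\Theta)$ \emph{admissible} if $\ga>1$, $M,q,\Theta>0$ and
\begin{equation}\label{adm}
\frac{\ga-1}{2\ga}<M^2<1,\qquad 2(\ga+1)M^2q<(1-M^2)^2 .
\end{equation}
The first condition says that $1<M_-<\infty$, and the second that the wave is overdriven. The following is classical \cite{FD}.

\begin{proposition}\label{p11}
For admissible parameters, \eqref{znd} has a steady solution equal to \eqref{up} for $x_1<0$ and given for $x_1>0$ by ${\bf u}=(\bar u,0)$, $\bar\tau=\bar u$, $\bar p=p_N+1-\bar u$ and
\begin{equation}\label{bg}
(1-M^2)(\bar u-1)-\frac{\ga+1}{2}M^2(\bar u-1)^2=q(1-\bar z),\qquad \bar u\frac{d\bar z}{dx_1}=-\bar z\,r(\bar T),
\end{equation}
with $\bar u(0)=\bar z(0)=1$. It satisfies $\inf(\bar c-\bar u)>0$ and $\inf\bar T>T_-$, and $\bar z$ decays exponentially.
\end{proposition}

Indeed, $\bar c^2-\bar u^2=M^{-2}\bar u\,\big((1-M^2)^2-2(\ga+1)M^2q(1-\bar z)\big)^{1/2}$, and $u(p_N+1-u)$ is concave on $[1,R]$. As usual we take $T_-<T_i<\inf\bar T$. We call this solution the background wave.

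Next we introduce the helical symmetry.

\begin{definition}
A \emph{spinning detonation wave} with circumference $L$ and spin speed $V>0$ is a piecewise smooth weak solution of \eqref{znd} on $\mathbb R\times\mathbb T_L$ with the following properties. It depends only on $x=x_1$ and $y=x_2+Vt$. Its only discontinuity is a compressive shock $x=f(y)$ with $f$ nonconstant. It equals \eqref{up} for $x<f(y)$, and $z\to0$ as $x\to+\infty$.
\end{definition}

Seen from the unburnt gas, such a wave moves rigidly by a screw motion of the cylinder. During one full turn it advances by the step $\sigma=RL/V$.

Put $(u,v)=(u_1,u_2+V)$ and $w=v/u$. By Galilean invariance, $(\rho,u,v,p,z)$ is a steady solution in the variables $(x,y)$. Its total enthalpy is conserved along streamlines and across the shock, so
\begin{equation}\label{ber}
\frac{u^2+v^2}{2}+\frac{\ga T}{\ga-1}+Qz=\frac{R^2+V^2}{2}+\frac{\ga T_-}{\ga-1}+Q .
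\end{equation}
Let $S=\log(p^{1/\ga}\tau)$, and define the stream function by $d\psi=\rho u\,dy-\rho v\,dx$. In the coordinates $(x,\psi)$ the remaining equations are
\begin{equation}\label{lag}
\p_x\frac{\tau}{u}=\p_\psi w,\qquad \p_xv=-\p_\psi p,\qquad
\p_xS=\frac{(\ga-1)Q}{\ga T}\frac{z\,r(T)}{u},\qquad \p_xz=-\frac{z\,r(T)}{u}.
\end{equation}
Given \eqref{ber} and the fourth equation, the third is equivalent to
\begin{equation}\label{mech}
u\p_xu+v\p_xv+\tau\p_xp=0.
\end{equation}
Ahead of the shock $\psi=y-Vx/R$. So the shock is a curve $x=\phi(\psi)$, $y=\psi+V\phi(\psi)/R$, with $\phi$ of period $L$. With $\chi=d\phi/d\psi$, the Rankine--Hugoniot conditions are \eqref{ber} and
\begin{equation}\label{rh}
\frac\tau u+\chi w=1+\frac{V\chi}{R},\quad u-R=-\Big(1+\frac{V\chi}R\Big)(p-p_-),\quad v-V=\chi(p-p_-),\quad z=1 .
\end{equation}

The system \eqref{znd} is hyperbolic, but the type of \eqref{lag} depends on the step. Define
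\begin{equation}\label{crit}
V_*=\inf_{x>0}\sqrt{\bar c^2-\bar u^2},\qquad \sigma_*=RL/V_* .
\end{equation}
If $\sigma>\sigma_*$, that is, if $V<V_*$, the first two equations in \eqref{lag} are uniformly elliptic for $(p,w)$ near the background wave. We find our solutions in this range.

\begin{theorem}\label{main}
There is a nonempty open set $\mathcal P$ of admissible parameters $(\ga,M,q,\Theta)$ with the following properties.
\begin{enumerate}[(i)]
\item For each element of $\mathcal P$ there are $\eps_0>0$ and even real analytic functions $k(\eps)>0$, $V(\eps)\in(0,V_*)$ on $(-\eps_0,\eps_0)$ such that, for $0<|\eps|<\eps_0$, the system \eqref{znd} has a spinning detonation wave with circumference $2\pi/k(\eps)$ and spin speed $V(\eps)$. Its front and the pressure just behind the front satisfy, in every $C^m$ norm,
\begin{equation}\label{exp}
f(y)=\frac{\eps}{k}\sin ky+O(\eps^2),\qquad p=p_N-\frac{4V\eps}{\ga+1}\cos ky+O(\eps^2).
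\end{equation}
The flow is $C^\infty$ in $x\ge f(y)$, and differs there uniformly by $O(\eps)$ from the background wave evaluated at $x-f(y)$. As $x\to+\infty$, $z$ tends to zero and $p,w$ tend to constants, at an exponential rate.

\item (Arbitrary heat release.) Let $q>0$ and let $I\subset(0,1)$ be a nonempty open interval. There is $\Theta_0$ such that for each $\Theta>\Theta_0$ there is $M_0>0$ with the following property. For almost every $(\ga,M)$ with $0<\frac{\ga-1}{2\ga}<M^2<M_0^2$, one has $(\ga,M,q,\Theta)\in\mathcal P$, and the waves in {\rm(i)} can be chosen with $V/\bar c(0)\in I$.

\item (Arbitrary $\ga\in(1,2)$.) Let $1<\ga<2$ and let $J\subset(\ga-1,\ga/2)$ be a compact interval. There is $\beta_0>0$ such that $(\ga,M,q,\Theta)\in\mathcal P$ for almost every $(M,q,\Theta)$ with
\[
0<q\Theta<\beta_0,\qquad q\Theta^2>\frac1{\beta_0},\qquad \frac{\ga+1}{2(\ga-1)\,q\Theta M_-^2}\in J .
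\]
\end{enumerate}
\end{theorem}

\begin{remark}
The set $\mathcal P$ is given by a condition on a linear ordinary differential equation (Definition \ref{def}). Part (i) needs no smallness of the parameters. By \eqref{exp} the pressure on the front has exactly one maximum, which traces a helix of step $\sigma$, as in single-headed spin. The waves are global in time and periodic in time in the frame of \eqref{up}.

The waves have small amplitude and no triple points, and the regimes (ii) and (iii) are strongly overdriven. We do not treat their stability, spin speeds $V\ge V_*$, or three-dimensional tubes with walls.
\end{remark}

Spinning detonation was observed by Campbell and Woodhead in 1926 \cite{CW}, and Fay \cite{Fay} gave an acoustic theory of it. Erpenbeck formulated the normal mode problem for the planar ZND wave \cite{E62}, and derived nonlinear transverse waves by a formal expansion \cite{E70}. Transverse structures have since been attributed to a Hopf bifurcation from the planar wave, on the basis of asymptotics and computation; see \cite{FD,BM,KS}. The limits behind (ii) and (iii) are familiar in that literature. Dispersion relations for $\ga$ near one or for weak heat release were obtained formally by Clavin, He and Williams \cite{CHW}, Short and Stewart \cite{SS}, and Daou and Clavin \cite{DC}. The relations \eqref{newt} and \eqref{weak} below are of this kind, and we derive them from the exact equations.

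On the rigorous side, Costanzino, Jenssen, Lyng and Williams \cite{CJLW} constructed curved ZND fronts for a short time. Lafitte, Williams and Zumbrun \cite{LWZ} proved Erpenbeck's criterion for linear high frequency instability. Texier and Zumbrun \cite{TZ} obtained one-dimensional galloping detonations for the reactive Navier--Stokes equations, and Pogan, Yao and Zumbrun \cite{PYZ} obtained transverse Hopf bifurcation for a class of viscous shocks in a channel. Both of these theorems use viscosity and assume the spectral crossing; see also the survey \cite{Z}. Recently Zhang and Zhou \cite{ZZ} proved the structural stability of steady cylindrical transonic shocks for the ZND system, where the perturbation of the front is forced by the boundary data. To our knowledge, the existence of a self-sustained nonplanar wave for \eqref{znd} had not been proved, even under a spectral hypothesis. The usual Hopf theorems do not apply, because the quasilinear hyperbolic problem loses derivatives, and entropy and vorticity waves travel downstream without damping.

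Our starting point is the paper of Ke and Weng \cite{KW} on smooth transonic flows in a concentric cylinder. They observed that, for helically symmetric flows, the step decides the type of the reduced equations. For suitable steps the decomposition of \cite{WX} then splits a problem of mixed type into an elliptic system for two unknowns and transport equations for the rest. (Weng and Yang \cite{WY} have since treated that problem without symmetry.) We apply this idea to a screw motion in space and time, and we regard the step as an unknown. The splitting is carried out in Lagrangian coordinates, as is standard for two-dimensional transonic shocks \cite{CCF}. The final argument is the classical two-parameter proof of the Hopf theorem \cite{CR}. It then remains to find neutral modes inside the elliptic range.

Section 2 studies the normal modes of the background wave and proves parts (ii) and (iii) of Theorem \ref{main}. Section 3 constructs the nonlinear waves.

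\section{Some properties of the background wave}

In this section we use the particle age $a=\int_0^xdx/\bar u$ as variable, and a prime denotes $d/da$. Set
\[
\bar r=r(\bar T),\qquad \hat p=\bar p/p_N=1+\ga M^2(1-\bar u),\qquad \hat T=\hat p\,\bar u,\qquad \bar M^2=\bar u^2/\bar c^2=M^2\bar u/\hat p .
\]
The subscript $\infty$ denotes values at $a=\infty$.

Let $k>0$, $0<V<V_*$, $\om=kV$ and $s=i\om$. We linearize \eqref{ber}--\eqref{rh} at the background wave, for which $\bar v=V$, with front displacement $\phi=e^{ik\psi}$. Denote the perturbations at fixed $(x,\psi)$ by $\dot p(a)e^{ik\psi}$, $\dot u(a)e^{ik\psi}$ and so on, and put
\[
j=\frac{\dot u-\dot\tau}{\bar u},\qquad m=\dot u+\dot p,\qquad N=ik\dot v,\qquad h=-q\dot z,\qquad \theta=\frac{\dot T}{\bar T}.
\]
Then \eqref{lag} and \eqref{mech} give
\begin{equation}\label{ode}
\begin{cases}
j'=s\dot u/\bar u-N,\qquad m'=s\dot p-\bar u'j,\qquad N'=k^2\bar u\dot p,\\[2pt]
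h'=-\bar rh+q\bar z\bar r\,\big(\Theta\theta/\hat T-\dot u/\bar u\big).
\end{cases}
\end{equation}
The relations $T=p\tau$ and \eqref{ber} give
\begin{equation}\label{alg}
\hat T\theta=\ga M^2\bar u\dot p+\hat p(\dot u-\bar uj),\qquad h=\hat T\theta+(\ga-1)M^2\Big(\bar u\dot u-\frac{sN}{k^2}\Big).
\end{equation}
After substituting $\dot p=m-\dot u$, the coefficient of $\dot u$ in the expression for $h$ is $\hat p(1-\bar M^2)>0$. So \eqref{alg} determines $\dot u,\dot p,\theta$ from $(j,m,N,h)$. Since $\bar\tau/\bar u$, $\bar u+\bar p$ and $\bar v$ are constant and $\bar z'(0)=-1$, the conditions \eqref{rh} give
\begin{equation}\label{ini}
j(0)=-m(0)=s\Big(1-\frac1R\Big),\qquad N(0)=-(R-1)k^2,\qquad h(0)=-q .
\end{equation}

Let
\begin{equation}\label{kap}
Y=N-\frac{s\dot u}{\bar u}=ik\bar u\dot w,\qquad
\ka=\big((1-\bar M_\infty^2)k^2\bar u_\infty^2-\bar M_\infty^2\om^2\big)^{1/2},\qquad \nu=\frac{s+\ka}{1-\bar M_\infty^2}.
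\end{equation}
Here $\ka>0$, because $V<V_*$. Suppose for a moment that $\bar u\equiv\bar u_\infty$. Then $\bar um-sN/k^2$ is constant, so \eqref{alg} yields $h'=\hat p(\bar M^2\dot p+\dot\tau)'$. Inserting this in the first line of \eqref{ode}, we obtain
\begin{equation}\label{const}
(1-\bar M^2)\dot p'=s\dot p+\bar uY-\frac{h'}{\hat p},\qquad
(1-\bar M^2)Y'=sY+\frac{\ka^2}{\bar u}\dot p-\frac{sh'}{\hat T}.
\end{equation}
Hence the limit of \eqref{ode} at $a=\infty$ has the eigenvalues
\begin{equation}\label{eig}
\nu,\qquad \frac{s-\ka}{1-\bar M_\infty^2},\qquad 0,\qquad -\bar r_\infty,
\end{equation}
and $Y+\ka\dot p/\bar u$ measures the growing mode. For the solution of \eqref{ode}--\eqref{ini} we therefore define
\begin{equation}\label{Delta}
\Delta(k,V)=\lim_{a\to\infty}e^{-\nu a}\Big(Y+\frac{\ka\dot p}{\bar u}\Big).
\end{equation}
This is a form of Erpenbeck's stability function \cite{E62} on the imaginary axis.

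\begin{lemma}\label{l21}
The limit \eqref{Delta} exists and is real analytic in $(k,V,\ga,M,q,\Theta)$. More generally, let these quantities be analytic functions of a parameter $\pi$ in an open set, and let $\pi_0$ lie in its closure. Regard the coefficients of the system for $(j,m,N,h)$, and those of $\dot u$ and $\dot p$, as functions of $(\bar z,\pi)$. Suppose that they, together with $\bar u,\bar r,s,\ka$ and \eqref{ini}, extend analytically to a neighborhood of $[0,1]\times\{\pi_0\}$, with $\bar u,\bar r>0$ and $\bar M_\infty^2<1$. Then $\Delta$ extends analytically to a neighborhood of $\pi_0$, and is given there by \eqref{Delta}.
\end{lemma}

\begin{proof}
It suffices to prove the second statement. Take $b>0$ with $\bar r\ge4b$ at $\pi_0$, and let $\pi$ vary in a small complex neighborhood of $\pi_0$. The solution of $\bar z'=-\bar z\bar r$ is holomorphic in $\pi$, and $|\bar z|\le Ce^{-3ba}$. With $Z=(j,m,N)$ the system has the form
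\[
Z'=A_\infty Z+O(\bar z)Z+O(1)h,\qquad h'=-\bar r_\infty h+O(\bar z)(Z,h).
\]
At $\pi_0$ we have $\Re\nu\ge0$, and no number in \eqref{eig} has a larger real part. So Gronwall's inequality gives $|(Z,h)|\le Ce^{(\Re\nu+b)a}$, uniformly in the neighborhood. The equation for $h$ then gives $|h|\le Ce^{(\Re\nu-2b)a}$.

Let $\ell Z$ be the value of $Y+\ka\dot p/\bar u$ for $\bar z=h=0$. By \eqref{const} and analytic continuation, $\ell A_\infty=\nu\ell$. Thus $(e^{-\nu a}\ell Z)'=O(e^{-2ba})$. The difference between $e^{-\nu a}\ell Z$ and the expression in \eqref{Delta} is also $O(e^{-2ba})$. So $\Delta$ is a uniform limit of holomorphic functions.
\end{proof}

\begin{definition}\label{def}
A pair $(k_0,V_0)\in(0,\infty)\times(0,V_*)$ is a \emph{regular neutral mode} if
\begin{enumerate}[(a)]
\item $\Delta(k_0,V_0)=0$, and the differential of $\Delta$, as a map from $\mathbb R^2$ to $\mathbb C\simeq\mathbb R^2$, is invertible there;
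\item $\Delta(nk_0,V_0)\ne0$ for every integer $n\ge2$.
\end{enumerate}
We let $\mathcal P$ be the set of admissible parameters which have a regular neutral mode.
\end{definition}

We first consider the limit $M\to0$. It forces $\ga\to1$, by \eqref{adm}. Fix $q,\Theta$, and replace $(k,V)$ by $\om$ and $K=k^2/M^2$. At $(\ga,M)=(1,0)$, \eqref{bg} reduces to
\begin{equation}\label{u0}
\bar u'=(1+q-\bar u)\,e^{\Theta(1-1/\bar u)},\qquad\bar u(0)=1 .
\end{equation}

\begin{proposition}\label{p23}
Let $\om>0$ and $K>\om^2$. Then $\Delta$ extends analytically in $(\ga,M,\om,K)$ to $(\ga,M)=(1,0)$, where
\begin{equation}\label{newt}
\Delta=\frac{\om^2-KH(\om)}{1+q},\qquad H(\om)=1+\int_0^\infty(1+i\om a)\,\bar u'(a)e^{-i\om a}\,da ,
\end{equation}
and $\bar u$ solves \eqref{u0}.
\end{proposition}

\begin{proof}
We have $M^2/k^2=1/K$, $(R-1)k^2=2(1-M^2)K/(\ga+1)$ and $1/R=(\ga+1)M^2/(2+(\ga-1)M^2)$. Also
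\[
\ka=M\big((1-\bar M^2_\infty)K\bar u_\infty^2-\om^2\bar u_\infty/\hat p_\infty\big)^{1/2},
\]
and the radicand is positive at $M=0$. So Lemma \ref{l21} applies.

At $(\ga,M)=(1,0)$ we have $\ka=0$, $\nu=s$, $\hat T=\bar u$, $q\bar z\bar r=\bar u'$ and $N\equiv-K$. The relations \eqref{alg} become $\theta=h/\bar u$ and $\dot u=\bar uj+h$. Since $\bar u''/\bar u'=-\bar r+\Theta\bar u'/\bar u^2$, we are left with
\[
j'=\frac{s\dot u}{\bar u}+K,\qquad h'=\frac{\bar u''}{\bar u'}h-\frac{\bar u'\dot u}{\bar u},\qquad j(0)=s,\quad h(0)=-q .
\]
Let $X$ solve $X'=sX+Ka\bar u$ with $X(0)=1$. Then the solution is
\[
j=\frac{sX}{\bar u}+Ka,\qquad h=-\frac{\bar u'X}{\bar u}.
\]
Indeed, these formulas give $\dot u/\bar u=(X/\bar u)'$, from which both equations follow. Put $X_1=s^2X+K(1+sa)\bar u$. Then
\[
Y=-j'=-\frac{X_1}{\bar u}+\frac{s\bar u'X}{\bar u^2},\qquad X_1'=sX_1+K(1+sa)\bar u',\qquad X_1(0)=s^2+K .
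\]
So $e^{-sa}X_1\to s^2+KH(\om)$, while $\bar u'X\to0$ and $\bar u\to1+q$. This is \eqref{newt}.
\end{proof}

Note that $\om^2/K=(V/\bar c(0))^2$. A neutral mode in the elliptic range therefore corresponds to a real value of $H$ in $(0,1)$. The next lemma finds one. Its proof shows that, for large $\Theta$, the curve $H$ spirals slowly into the point $1$.

\begin{lemma}\label{l24}
Let $q>0$ and $0<d_1<d_2<1$. For every sufficiently large $\Theta$ there is $\om_0>0$ such that
\[
H(\om_0)\in[d_1,d_2],\qquad \Im\frac{dH}{d\om}(\om_0)\ne0,\qquad H(n\om_0)\ne H(\om_0)\quad\text{for all }n\ge2 .
\]
\end{lemma}

\begin{proof}
Write \eqref{u0} as $\bar u'=g(\bar u)$. The function $\log g$ is strictly concave. For large $\Theta$ its maximum is attained at a point $u_m\in(1,1+q)$, and $u_m\to1+q$ as $\Theta\to\infty$. Multiplying $g$ by a constant only rescales $a$ and $\om$, so we may assume $\bar u(1)=u_m$. Then $\bar u''\ge0$ on $(0,1)$ and $\bar u''\le0$ on $(1,\infty)$.

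\emph{Step 1.} Let $a(u)$ be the inverse of $\bar u$. We claim that
\begin{equation}\label{conc}
\int_0^\infty(a-1)^2\bar u'\,da=\int_1^{1+q}(a(u)-1)^2du\to0\qquad\text{as }\Theta\to\infty .
\end{equation}
Fix $u\in(1,1+q)$ and put $\tilde u=(1+u)/2$. For large $\Theta$ we have $u<u_m$, so $1\ge a(\tilde u)\ge(\tilde u-1)/g(\tilde u)$. Since $g(u)/g(\tilde u)\to\infty$, we get $g(u)\to\infty$, and hence
\[
0\le1-a(u)\le q/g(u)\to0 .
\]
By dominated convergence the integral over $(1,u_m)$ tends to zero. For $u>u_m$ we have $g(u)\ge g(u_m)(1+q-u)/q$, and so
\[
0\le a(u)-1\le\frac{q}{g(u_m)}\log\frac{q}{1+q-u}.
\]
As $g(u_m)\to\infty$, this proves \eqref{conc}.

\emph{Step 2.} Let $G(\om)=e^{i\om}(H(\om)-1)$. By \eqref{conc}, $G(\om)\to q(1+i\om)$ for fixed $\om$ as $\Theta\to\infty$. So $|G(2/q)|>1$ for large $\Theta$. For fixed $\Theta$, an integration by parts and the Riemann--Lebesgue lemma show that $G(\om)\to0$ as $\om\to\infty$.

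With $F(a)=a(a-1)^2$, two differentiations and an integration by parts give
\[
\frac{d^2G}{d\om^2}=\int_0^\infty\big((a^2-1)\bar u'-(F\bar u')'\big)e^{-i\om(a-1)}\,da .
\]
Since $F(0)=F(1)=0$, and $\bar u''$ has a fixed sign on each side of $1$, we have $\int F|\bar u''|\le\int|F'|\bar u'$. Thus, by \eqref{conc},
\[
\mu:=\sup_\om\Big|\frac{d^2G}{d\om^2}\Big|\le C\int_0^\infty\big(|a-1|+(a-1)^2\big)\bar u'\,da\to0\qquad\text{as }\Theta\to\infty .
\]

\emph{Step 3.} Let $\om_*>2/q$ be the largest number with $|G(\om_*)|=1-d_1$. On $[\om_*,\infty)$ we have $|G|\le1-d_1$. Taylor's formula with increment $2/\sqrt\mu$ therefore gives $|dG/d\om|\le2\sqrt\mu$ on this half-line. For large $\Theta$ it follows that $|G|\ge1-d_2$ on $[\om_*,\om_*+4\pi]$, and that
\begin{equation}\label{arg}
\frac{d}{d\om}\arg(H-1)=-1+\Im\Big(\frac1G\frac{dG}{d\om}\Big)\le-\frac12\qquad\text{if }\om\ge\om_*\text{ and }|G|\ge1-d_2 .
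\end{equation}
So $H-1$ is real and negative at some point of $[\om_*,\om_*+4\pi]$. Hence the set $\{\om\ge\om_*:H(\om)\in[d_1,d_2]\}$ is nonempty. It is compact, because $H\to1$ at infinity. Let $\om_0$ be its largest element. The second assertion follows from \eqref{arg}, and the third from the maximality of $\om_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(ii)]
Choose $d_1<d_2$ with $[\sqrt{d_1},\sqrt{d_2}]\subset I$. Take $\om_0$ from Lemma \ref{l24}, and put $K_0=\om_0^2/H(\om_0)$. The function \eqref{newt} vanishes at $(\om_0,K_0)$. There its $K$-derivative is real and nonzero, and its $\om$-derivative is not real. The implicit function theorem gives a nondegenerate zero $(\om,K)$ of $\Delta$, analytic in $(\ga,M)$ near $(1,0)$.

Let $O=\{(\ga,M):M>0,\ 0<\frac{\ga-1}{2\ga}<M^2<M_0^2\}$ with $M_0$ small. On $O$ put $k_0=M\sqrt K$ and $V_0=\om/k_0$. As $M\to0$, we have $M^2V_0^2\to H(\om_0)$ and $M^2V_*^2\to1$. So $V_0<V_*$, $V_0/\bar c(0)\in I$, and condition (a) holds.

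For each $n\ge2$, the function $\Delta(nk_0,V_0)$ is real analytic on the connected set $O$. By Proposition \ref{p23} its limit at $(1,0)$ is
\[
\frac{n^2K_0\big(H(\om_0)-H(n\om_0)\big)}{1+q}\ne0 .
\]
Its zero set therefore has measure zero. Condition (b) holds outside the countable union of these sets.
\end{proof}

We turn to weak heat release. Fix $\ga\in(1,2)$, and replace $(M,q,\Theta,k,V)$ by the parameters $(\beta,q_1,\varrho,\ka_1,\alpha)$ defined by
\begin{equation}\label{scal}
\beta=q\Theta,\qquad q=\beta^2q_1,\qquad\delta=\frac{2(\ga-1)}{\ga+1}\beta\varrho,\qquad\ka=\beta\ka_1,\qquad\om=(1-M^2)\alpha .
\end{equation}
Here $M$ is an analytic function of $\delta$, with $M^2=\frac{\ga-1}{2\ga}$ at $\delta=0$, and $k$ is recovered from \eqref{kap}.

\begin{proposition}\label{p25}
For $\alpha>0$, the function $\Delta/\beta$ extends analytically to $\beta=0$. There, with $\lambda=\alpha^2/(1+\alpha^2)$,
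\begin{equation}\label{weak}
-\frac{\ga+1}{4s}\,\frac{\Delta}{\beta}=\ka_1-M^2\lambda(2\lambda-\ga)+i\alpha M^2\big(\varrho-\lambda(\ga+1-2\lambda)\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{bg}, $(\hat T-1)/q$ is analytic at $q=0$. Hence $\bar r=\exp(\beta(\hat T-1)/(q\hat T))$ is analytic in $(q,\beta)$. The parameter $\Theta$ enters \eqref{ode} otherwise only through $\beta$. By Lemma \ref{l21}, $\Delta$ is analytic in the independent variables $(q,\beta,\delta,\ka,\alpha)$ near $q=\beta=\delta=\ka=0$. Since $q=O(\beta^2)$ in \eqref{scal}, it suffices to put $q=0$ and expand to first order in $(\beta,\delta,\ka)$.

For $q=0$ we have $\bar u=\hat p=1$, so \eqref{const} holds exactly. It gives $(Y+\ka\dot p)'=\nu(Y+\ka\dot p)-\nu h'$. From \eqref{alg} and \eqref{ini},
\[
h(0)=0,\quad \dot p(0)=-\frac{4s}{\ga+1},\quad\dot\tau(0)=\frac{4\delta s}{\ga+1},\quad Y(0)=-\frac{2}{\ga+1}\Big(\frac{\ka^2}{M^2}+\delta s^2\Big).
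\]
Therefore
\begin{equation}\label{q0}
\Delta=-\frac{2}{\ga+1}\Big(\frac{\ka^2}{M^2}+2\ka s+\delta s^2\Big)-\nu^2\int_0^\infty e^{-\nu a}h\,da .
\end{equation}

If $\beta=0$, then $h\equiv0$. If also $\delta=\ka=0$, then $\nu=i\alpha$, $Y\equiv0$, $\dot p=\dot p(0)e^{\nu a}$, and $M^2\dot p+\dot\tau$ is constant. So the temperature perturbation $\theta=\ga M^2\dot p+\dot\tau$ equals
\[
\theta_0=M^2\dot p(0)\big(1+(\ga-1)e^{\nu a}\big).
\]
At this point $h_1=\p_\beta h$ solves $h_1'=-h_1+e^{-a}\theta_0$ with $h_1(0)=0$. Thus
\[
\int_0^\infty e^{-\nu a}h_1\,da=M^2\dot p(0)\Big(\frac1{(1+\nu)^2}+\frac{\ga-1}{1+\nu}\Big).
\]
To first order, \eqref{q0} now reads
\[
-\frac{\ga+1}{4s}\Delta=\ka+\frac{\delta s}{2}+\beta M^2\alpha^2\Big(\frac1{(1+i\alpha)^2}+\frac{\ga-1}{1+i\alpha}\Big).
\]
The last term equals $\beta M^2\lambda\big(\ga-2\lambda-i\alpha(\ga+1-2\lambda)\big)$. To the same order, $\delta s/2=i\alpha M^2\beta\varrho$. This proves \eqref{weak}.
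\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(iii)]
On $(\ga/2,1)$ the function $\lambda(\ga+1-2\lambda)$ has negative derivative, and it decreases from $\ga/2$ to $\ga-1$. So for $\varrho\in J$ the right side of \eqref{weak} has a nondegenerate zero $(\ka_1,\alpha)$ with
\[
\ga/2<\lambda<1,\qquad\ka_1=M^2\lambda(2\lambda-\ga)>0 .
\]
By the implicit function theorem, it continues analytically to $|\beta|,|q_1|<\beta_0$ and $\varrho$ near $J$. For $\beta,q_1>0$, let $(k_0,V_0)$ be the corresponding pair. By \eqref{kap},
\[
\bar c_\infty^2-\bar u_\infty^2-V_0^2=\frac{\ka^2}{k_0^2\bar M_\infty^2}\ge\frac{\beta^2}{C}.
\]
The oscillation of $\bar c^2-\bar u^2$ along the background wave is at most $Cq=C\beta^2q_1$. So $V_0<V_*$ if $\beta_0$ is small, and condition (a) holds.

Replacing $k_0$ by $nk_0$ multiplies $\ka_1$ and $\alpha$ by $n$. For $n\ge2$ this increases $\lambda$ within $(\ga/2,1)$, so the imaginary part of \eqref{weak} is no longer zero. Thus the analytic function $\Delta(nk_0,V_0)$ does not vanish identically on $\{0<\beta,q_1<\beta_0,\ \varrho\in J\}$, and (b) holds almost everywhere on this set. Since $q_1=1/(q\Theta^2)$, this is the set in the theorem.
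\end{proof}

\section{Spinning detonation waves of small amplitude}

In this section we prove part (i) of Theorem \ref{main} and the openness of $\mathcal P$. Fix parameters in $\mathcal P$ and a regular neutral mode $(k_0,V_0)$.

We begin by separating the elliptic and hyperbolic unknowns. Let
\[
U=(U^e,U^h),\qquad U^e=(p,w),\qquad U^h=(S,z).
\]
Near the background values $\bar U$, the relations $\tau=e^Sp^{-1/\ga}$, $v=wu$ and \eqref{ber} make $\tau,u,v$ analytic functions of $(U,V)$. A direct computation gives
\[
\mathcal A:=\frac{\p(\tau/u,v)}{\p(p,w)}=\frac1{u^2+v^2}
\begin{pmatrix}\dfrac{\tau^2}{u}\Big(1-\dfrac{u^2+v^2}{c^2}\Big)&\tau v\\[8pt]-\tau v&u^3\end{pmatrix},
\qquad\det\mathcal A=\frac{\tau^2(1-u^2/c^2)}{u^2+v^2}>0 .
\]
We fix the shock and the period by setting $\xi=x-\phi(\psi)$ and $\eta=k\psi$, where $k=2\pi/L$. The first two equations in \eqref{lag} become
\begin{equation}\label{str}
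\p_\xi\Big(\frac\tau u+\chi w\Big)=k\p_\eta w,\qquad\p_\xi(v-\chi p)=-k\p_\eta p .
\end{equation}
Both $\p_\xi S$ and $\p_\xi z$ contain the factor $z$. So the whole problem takes the form
\begin{equation}\label{sys}
\begin{cases}
\p_\xi U^e=k\,\mathcal B(U,\chi,V)\p_\eta U^e+z\,g^e(U,\chi,V),&\xi>0,\ \eta\in\mathbb T_{2\pi},\\
\p_\xi U^h=z\,g^h(U,V),&\xi>0,\ \eta\in\mathbb T_{2\pi},\\
U(0,\eta)=U_{sh}(\chi(\eta),V),\qquad\int_0^{2\pi}\chi\,d\eta=0 .
\end{cases}
\end{equation}
Here $\mathcal B=(\mathcal A+\chi\mathcal J)^{-1}\mathcal J$ with $\mathcal J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The state $U_{sh}$ is the compressive solution of \eqref{ber} and \eqref{rh}, given by the usual oblique shock formulas. All these functions are analytic.

The upstream normal velocity is $u_n=R-V\chi+O(\chi^2)$, and the pressure behind the shock is $(2u_n^2/R-(\ga-1)p_-)/(\ga+1)$. So the real vector ${\bf e}=\p_\chi U_{sh}(0,V)$ has first component
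\begin{equation}\label{e1}
{\bf e}_1=-\frac{4V}{\ga+1}\ne0 .
\end{equation}
At the background wave the matrix $\bar{\mathcal B}(\xi)$ has the eigenvalues
\begin{equation}\label{lam}
\lambda_\pm=\frac{V\mp i\bar u\sqrt{1-(\bar u^2+V^2)/\bar c^2}}{\bar u(1-\bar M^2)} .
\end{equation}
For $V<V_*$ they stay away from the real axis. This is where the condition $\sigma>\sigma_*$ is used.

\begin{lemma}[Return to the physical variables]\label{l31}
Let $(U,\chi)$ be a smooth solution of \eqref{sys}, with $(k,V)$ near $(k_0,V_0)$ and $\sup|U-\bar U|+\sup|\chi|$ small. Assume that $\chi\not\equiv0$ and that $z\to0$ uniformly as $\xi\to\infty$. Then $(U,\chi)$ defines a spinning detonation wave with circumference $L=2\pi/k$ and spin speed $V$.
\end{lemma}

\begin{proof}
Let $\phi(\psi)$ be the primitive of $\chi$ with mean zero. By \eqref{str} and the first condition in \eqref{rh}, there is a function $y(\xi,\psi)$ with
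\[
\p_\xi y=w,\qquad\p_\psi y=\tau/u+\chi w,\qquad y(0,\psi)=\psi+V\phi(\psi)/R .
\]
It satisfies $y(\xi,\psi+L)=y(\xi,\psi)+L$. Put $x=\xi+\phi(\psi)$, and extend $\bar w=V/\bar u$ by its value at $0$ to $x<0$. The differential of $(\xi,\psi)\mapsto(x,y-\int_0^x\bar w)$ is uniformly close to the identity on the half-plane $\xi\ge0$. So $(\xi,\psi)\mapsto(x,y)$ is a diffeomorphism onto the closed region to the right of the front.

We have $d\psi=\rho u\,dy-\rho v\,dx$, which gives conservation of mass. The second equation in \eqref{lag} is the $y$-component of the momentum equation, and \eqref{mech} is its component along the velocity. As $u>0$, the full momentum equation holds. The energy equation follows from \eqref{ber}, and the reaction equation is the last one in \eqref{lag}. The jump conditions hold by the choice of $U_{sh}$.
\end{proof}

We now define the solution space. Choose $b>0$ such that
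\begin{equation}\label{b}
\bar r/\bar u\ge2b,\qquad k|\Im\lambda_\pm|\ge2b
\end{equation}
for all $\xi\ge0$ and all $(k,V)$ near $(k_0,V_0)$. Then $\bar z\le e^{-2b\xi}$. For a continuous function $F(\xi)$ write $|F|_b=\sup e^{b\xi}|F|$ and $|F|_0=\sup|F|$. For real functions $F(\xi,\eta)=\sum F_{(n)}(\xi)e^{in\eta}$ and $\chi(\eta)=\sum\chi_{(n)}e^{in\eta}$ put
\[
\|F\|_0=\sum_ne^{|n|}|F_{(n)}|_0,\qquad\|F\|_b=\sum_ne^{|n|}|F_{(n)}|_b,\qquad[\chi]_l=\sum_n(1+|n|)^le^{|n|}|\chi_{(n)}| .
\]
The norms $\|\cdot\|_0$, $[\cdot]_0$ and $[\cdot]_1$ are submultiplicative, and $\|FG\|_b\le\|F\|_0\|G\|_b$.

Set $W=U-\bar U=(W_1,\dots,W_4)$. Let $\mathcal X$ be the Banach space of pairs $(W,\chi)$ with $\chi_{(0)}=0$ and
\[
\|W\|_0+\|\p_\xi W\|_b+\|\p_\eta W^e\|_b+\|W_4\|_b+[\chi]_1<\infty .
\]
The entropy $W_3$ and the mean of $W^e$ are not required to decay. This leaves room for the shear flow which the front leaves behind. Let $\mathcal Y$ be the space of pairs $(F(\xi,\eta),\varphi(\eta))$, each with values in $\mathbb R^4$, such that
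\[
\|F\|_b+[\varphi^e]_1+[\varphi^h]_0<\infty .
\]

The coefficients in \eqref{sys} have power series in $(W,\chi,V-V_0)$ which converge uniformly in $\xi$. Each nonlinear term in the differential equations contains one of the decaying factors $\p_\eta W^e$, $\bar z$, $W_4$. So \eqref{sys} can be written as
\[
\mathcal F(W,\chi,k,V)=0,
\]
where $\mathcal F$ is real analytic from a neighborhood of $(0,0,k_0,V_0)$ in $\mathcal X\times\mathbb R^2$ to $\mathcal Y$, and $\mathcal F(0,0,k,V)=0$.

The derivative of $\mathcal F$ in $(W,\chi)$ at $(0,0,k,V)$ acts on each Fourier mode separately. Dropping the subscript $(n)$, we must solve
\begin{equation}\label{mode}
\begin{cases}
\p_\xi W^e=ink\bar{\mathcal B}W^e+O(1)W_4+O(\bar z)(W,\chi)+F^e,\\
\p_\xi W_3=O(1)W_4+O(\bar z)W+F_3,\\
\p_\xi W_4=-(\bar r/\bar u)W_4+O(\bar z)W+F_4,\\
W(0)=\chi{\bf e}+\varphi .
\end{cases}
\end{equation}
The coefficients written as $O(\cdot)$ are analytic functions of $\bar z$ and do not depend on $n$. By complex conjugation it suffices to take $n\ge0$. For $n\ge1$ we call a solution \emph{decaying} if $|W^e|_b+|W_3|_0+|W_4|_b<\infty$.

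\begin{lemma}\label{l32}
Let $|F|_b<\infty$.
\begin{enumerate}[(1)]
\item For $n=0$ and $\chi=0$, the solution of \eqref{mode} satisfies
\[
|W|_0+|\p_\xi W|_b+|W_4|_b\le C(|F|_b+|\varphi|).
\]
\item There is $n_0$ such that, for $n\ge n_0$, \eqref{mode} has a unique decaying solution $(W,\chi)$, and
\[
n(|W^e|_b+|\chi|)+|W_3|_0+|W_4|_b+|\p_\xi W|_b\le C(|F|_b+n|\varphi^e|+|\varphi^h|).
\]
The constants $n_0$ and $C$ do not depend on $n$, and are locally uniform in all the parameters.
\item For each $n\ge1$ and each $\chi\in\mathbb C$, the limit
\[
d(W)=\lim_{\xi\to\infty}e^{-n\nu a(\xi)}\big(ink\bar uW_2+n\ka W_1/\bar u\big)
\]
exists and is a bounded linear functional of $(\chi,\varphi,F)$. The solution is decaying if and only if $d(W)=0$. If $F=0$ and $\varphi=0$, then
\begin{equation}\label{dD}
d(W)=\frac{\Delta(nk,V)}{ink}\,\chi .
\end{equation}
If $F=0$ and $\chi=0$, then $d(W)\ne0$ for some $\varphi$.
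\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider first the equations for $W^h$, with $W^e$ given. By \eqref{b} and Duhamel's formula for $W_4$,
\[
|W_4(\xi)|+\int_0^\xi|W_4|\le C\Big(|W_4(0)|+|F|_b+\int_0^\xi e^{-2b\xi'}|W|\,d\xi'\Big).
\]
Integrate the equation for $W_3$ and apply Gronwall's inequality, and then return to the equation for $W_4$. This gives
\begin{equation}\label{tr}
|W_3|_0+|W_4|_b\le C\big(|W^h(0)|+|W^e|_0+|F|_b\big).
\end{equation}
For $n=0$ and $\chi=0$, the equations for $W_1,W_2$ have the same form as that for $W_3$. The same argument then proves (1).

(2) By \eqref{lam}, $\bar{\mathcal B}$ is diagonalized by a matrix $P(\xi)$ such that $P$, $P^{-1}$ and $\p_\xi P$ are bounded. The components $W_\pm$ of $P^{-1}W^e$ satisfy
\[
\p_\xi W_\pm=ink\lambda_\pm W_\pm+G_\pm,\qquad W_\pm(0)=\chi{\bf e}_\pm+\varphi_\pm,
\]
where $G$ collects all the other terms and $\pm\Re(ink\lambda_\pm)\ge2nb$. The vector $({\bf e}_1,{\bf e}_2)$ is real and nonzero by \eqref{e1}. It cannot be an eigenvector of the real matrix $\bar{\mathcal B}(0)$, whose eigenvalues are not real. Hence ${\bf e}_+\ne0$.

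Given $G$, integrate the equation for $W_+$ from $+\infty$. Determine $\chi$ from $W_+(0)$, and then integrate the equation for $W_-$ from $0$. We obtain
\[
n(|W^e|_b+|\chi|)\le C(|G|_b+n|\varphi^e|).
\]
On the other hand, $W^h$ is determined by $(W^e,\chi)$ and the data, and \eqref{tr} gives
\[
|G|_b\le C(|W^e|_b+|\chi|+|F|_b+|\varphi^h|).
\]
For large $n$ the resulting affine map of $(W^e,\chi)$ is a contraction. This gives existence, uniqueness and the estimate, with $\p_\xi W$ bounded from the equations.

(3) The coefficient matrix of \eqref{mode} converges at the rate $e^{-2b\xi}$. Its limit is block triangular, with eigenvalues
\[
\mu_+=ink\lambda_+(\infty)=n\nu/\bar u_\infty,\qquad ink\lambda_-(\infty),\qquad0,\qquad-\bar r_\infty/\bar u_\infty .
\]
Only $\mu_+$ has positive real part. By variation of constants and Gronwall's inequality, $e^{-\mu_+\xi}W$ converges to a multiple of the corresponding eigenvector, and this multiple is a bounded functional of the data. Since $a(\xi)-\xi/\bar u_\infty$ has a limit, \eqref{kap} and \eqref{const} show that $d(W)$ is a nonzero constant times that multiple. For $F=0$ and $\chi=0$, a solution which equals the eigenvector at a sufficiently large $\xi$ has $d(W)\neq0$.

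A decaying solution clearly has $d(W)=0$. Conversely, suppose that $d(W)=0$ and $W=O(e^{\vartheta\xi})$ with $0<\vartheta\le\Re\mu_+$. Then $W$ solves the limit system with a source of size $O(e^{(\vartheta-2b)\xi}+e^{-b\xi})$. Integrating the growing component from $+\infty$ and the others from $0$, we get $W=O(1+e^{(\vartheta-b)\xi})$. After finitely many such steps $W$ is bounded. The source is then $O(e^{-b\xi})$, and \eqref{b} gives first $|W_4|_b<\infty$ and then $|W^e|_b<\infty$.

It remains to prove \eqref{dD}. For every small $\phi$, the function $\bar U(\xi+\phi(\psi))$, with $\bar U$ continued analytically past $0$, solves the differential equations in \eqref{sys}. Hence, if $W$ solves \eqref{mode} with $\chi=ink$, $F=0$ and $\varphi=0$, then $W-\p_\xi\bar U$ is the perturbation at fixed $(x,\psi)$ produced by $\phi=e^{ink\psi}$. This is the solution of \eqref{ode}--\eqref{ini} with $nk$ in place of $k$. Since $\p_\xi\bar U$ decays, \eqref{Delta} gives $d(W)=\Delta(nk,V)$.
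\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(i)]
By Lemma \ref{l32}\,(3) there is $\varphi_*\in\mathbb C^4$ such that the solution of \eqref{mode} with $n=1$, $F=0$, $\chi=0$, $\varphi=\varphi_*$ has $d(W)=d_*(k,V)\ne0$ at $(k_0,V_0)$. The limit defining $d_*$ is locally uniform in $(k,V)$, so $d_*$ is continuous. We introduce an extra unknown $\zeta\in\mathbb C$ and consider
\begin{equation}\label{ext}
\mathcal F(W,\chi,k,V)=\big(0,\,2\Re(\zeta\varphi_*e^{i\eta})\big),\qquad\chi_{(1)}=\eps/2 .
\end{equation}

We claim that the linearization of \eqref{ext} in $(W,\chi,\zeta)$ at $(0,0,0)$ and $(k_0,V_0)$ is an isomorphism from $\mathcal X\times\mathbb C$ onto $\mathcal Y\times\mathbb C$. The mode $n=0$ is covered by Lemma \ref{l32}\,(1). For $n=1$ the value of $\chi$ is prescribed, and the condition $d(W)=0$ determines $\zeta$, since $d_*\ne0$. For $n\ge2$ that condition determines $\chi$, by \eqref{dD} and Definition \ref{def}\,(b). So each mode has a bounded inverse. By Lemma \ref{l32}\,(2) the bounds are uniform in $n$, and summing over $n$ proves the claim.

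The analytic implicit function theorem now gives a unique small solution $(W,\chi,\zeta)$ of \eqref{ext}, analytic in $(\eps,k,V)$ near $(0,k_0,V_0)$. It vanishes for $\eps=0$. Thus $\zeta=\eps\,\zeta_1(\eps,k,V)$ with $\zeta_1$ analytic. Differentiate \eqref{ext} in $\eps$ at $\eps=0$ and take the mode $n=1$. The result is a decaying solution of \eqref{mode} with $\chi=1/2$, $\varphi=\zeta_1\varphi_*$ and $F=0$. By Lemma \ref{l32}\,(3),
\[
\zeta_1(0,k,V)=-\frac{\Delta(k,V)}{2ik\,d_*(k,V)} .
\]
By Definition \ref{def}\,(a), this function vanishes at $(k_0,V_0)$ and has an invertible differential there. A second application of the implicit function theorem gives analytic functions $k(\eps)$, $V(\eps)$ with $\zeta_1(\eps,k(\eps),V(\eps))=0$. Along this curve $\mathcal F=0$, and
\[
\|(W,\chi)\|_{\mathcal X}\le C|\eps|,\qquad[\chi-\eps\cos\eta]_1\le C\eps^2 .
\]
The second bound holds because the $\eps$-derivative at $0$ contains only the modes $n=\pm1$.

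The construction also gives local uniqueness. After a translation in $\eta$, any small solution of $\mathcal F=0$ with $(k,V)$ near $(k_0,V_0)$ has real $\chi_{(1)}$. It then solves \eqref{ext} with $\zeta=0$, so it is either trivial or lies on the curve. The translation by $\pi$ changes the sign of $\eps$, so $k(\eps)$ and $V(\eps)$ are even.

The weight $e^{|n|}$ makes $W$, $\p_\xi W$ and $\chi$ analytic in $\eta$. By \eqref{sys}, $W$ is then $C^\infty$ in $\xi\ge0$. The definition of $\mathcal X$ shows that $z$, $\p_\xi U^e$ and $\p_\eta U^e$ are $O(e^{-b\xi})$. Hence $p$ and $w$ converge exponentially to constants. For small $\eps\ne0$, Lemma \ref{l31} yields a spinning detonation wave. On its front $y=\psi+O(\eps)$, so \eqref{exp} follows from the expansion of $\chi$ and \eqref{e1}. Since $\xi=x-f(y)+O(\eps)$ and $\bar U$ is Lipschitz, the flow differs by $O(\eps)$ from the background wave at $x-f(y)$.

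Finally, $\mathcal P$ is open. A nondegenerate zero of $\Delta$ with $V<V_*$ persists under small changes of $(\ga,M,q,\Theta)$, by Lemma \ref{l21}. Parts (2) and (3) of Lemma \ref{l32} show that $\Delta(nk,V)\ne0$ for $n\ge n_0$, locally uniformly in the parameters. The finitely many remaining conditions in Definition \ref{def}\,(b) are open. The proof is complete.
\end{proof}

\end{document}
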